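\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\uu}{\underline{u}}
\newcommand{\La}{\Lambda}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Degenerate Monge-Amp\`ere equations with arbitrary boundary]{$C^{1,1}$ regularity for degenerate complex Monge-Amp\`ere equations with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish $C^{1,1}$ regularity up to the boundary for degenerate complex Monge-Amp\`ere equations on compact Hermitian manifolds, with no condition on the Levi form of the boundary and with a reference form which is big but need not be nef. The subsolution is required to be positive in the complex tangential directions at the boundary, and examples show that this cannot be omitted. We also obtain the local $C^{1,1}$ regularity of geodesics and envelopes in big classes.
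\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,\omega)$, $n\ge2$, be a compact connected Hermitian manifold with boundary, that is, the closure of a smoothly bounded domain in a complex manifold. Given a smooth real $(1,1)$ form $\theta$ and a function $f\ge0$, we study the Dirichlet problem
\begin{equation}\label{DP}
(\theta+\ddbar\vp)^n=f\omega^n,\qquad \theta+\ddbar\vp\ge0,\qquad \vp|_{\de M}=\vp_0 .
\end{equation}
When $f$ is smooth and positive, a smooth subsolution gives a smooth solution whatever the shape of $\de M$, by work of B. Guan \cite{Gu} and Guan-Li \cite{GL}. When $f$ vanishes, $C^{1,1}$ is the best regularity one can expect, and for general boundary values it is known under two opposite assumptions on the Levi form.

On strictly pseudoconvex domains in $\mathbb C^n$ it is a theorem of Krylov \cite{Kr}, for which Dinew-Sroka \cite{DS} recently gave an analytic proof. For Levi-flat or weakly pseudoconcave boundary, Laplacian bounds were obtained in \cite{Ch,Bl2,PS,Bo} (see \cite{Yu} for Hermitian manifolds), and Chu-Tosatti-Weinkove \cite{CTW0} bounded the real Hessian. In \cite{CTW} the same authors allowed $\theta$ to degenerate along a divisor disjoint from $\de M$. Chu-McCleerey \cite{CM} then treated nef and big forms whose singular set may meet $\de M$, again for weakly pseudoconcave boundary. The question whether Krylov's approach extends to non-pseudoconvex domains carrying a subsolution is raised in \cite{An}. In this paper we remove both the condition on the Levi form and the nefness.

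We work in the following setting. Assume that there are a closed set $E\subsetneq M$ and a smooth function $\psi\le-1$ on $M\setminus E$, tending to $-\infty$ at $E$, such that
\begin{equation}\label{psi}
\theta+\ddbar\psi\ge\delta\omega,\qquad |\nabla^k\psi|\le Ce^{-B\psi}\quad(1\le k\le4),
\end{equation}
for positive constants $\delta,B,C$. We call a smooth function on $M\setminus E$ \emph{tame} if its first four derivatives satisfy a bound of this form. The set $E$ may be empty and may meet $\de M$, and $\theta$ need not be closed.

The potential of a K\"ahler current with analytic singularities satisfies \eqref{psi}; see e.g. \cite[Lemma 2.1]{GM}. In the setting of \cite{CTW} one takes $\psi=\delta\log|s|^2_h$, up to a constant.

\begin{theorem}\label{main}
Let $M,\theta,E,\psi$ be as above, with $\de M\neq\emptyset$, and let $f\ge0$ with $f^{1/n}\in C^{1,1}(M)$. Let $\vp_0$ be tame, with $\psi-C\le\vp_0\le C$ and
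$$\theta+\ddbar\vp_0\ge0,\qquad(\theta+\ddbar\vp_0)^n\ge f\omega^n\qquad\text{on }M\setminus E.$$
Assume that at the points of $\de M\setminus E$,
\begin{equation}\label{strict}
\theta+\ddbar\vp_0\ge C^{-1}e^{B\psi}\omega\qquad\text{on }T^{1,0}\de M.
\end{equation}
Then \eqref{DP} has a solution $\vp$ on $M\setminus E$ which is bounded above, satisfies $\vp\ge\vp_0$, and lies in $C^{1,1}_{\rm loc}(M\setminus E)$, up to the boundary. Moreover $|\nabla^2\vp|\le C'e^{-B'\psi}$ for some constants $B',C'$.

If $f=0$, then on $M\setminus E$ the function $\vp$ is the upper envelope of all $\theta$-psh functions $v$ which are bounded above and satisfy $\limsup v\le\vp_0$ at each point of $\de M\setminus E$.
\end{theorem}

If $E\cap\de M=\emptyset$, then \eqref{strict} just says that $\theta+\ddbar\vp_0$ is positive definite on the complex tangent spaces of $\de M$. In particular, Krylov's theorem holds on every smoothly bounded domain in $\mathbb C^n$ with a smooth strictly psh subsolution. A condition like \eqref{strict}, imposed in all directions, appears in \cite{CM}. There the boundary data are given by approximation, with bounds on two derivatives where we ask for four. We do not know whether $f^{1/n}$ can be replaced by $f^{1/(n-1)}$.

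It is natural to ask whether \eqref{strict} can be removed as well. It cannot, even if one only wants interior regularity.

\begin{theorem}\label{sharp}
In each of the following cases there is a smooth $\vp_0$ with $\theta+\ddbar\vp_0\ge0$ on $M$ for which the solution of \eqref{DP} with $f=0$ behaves as stated.
\begin{enumerate}
\item[(i)] $M$ is the closure of a certain smoothly bounded domain in $\mathbb C^2$ and $\theta=0$. The solution is not $C^1$ in the interior.
\item[(ii)] $M$ is a certain compact surface with weakly pseudoconcave boundary and $\theta$ is K\"ahler. The Laplacian of the solution is unbounded near an interior point.
\end{enumerate}
\end{theorem}

In the arXiv version of \cite{CTW}, Theorem 1.1 is stated for merely semipositive $\theta+\ddbar\vp_0$. The boundary estimates quoted in its proof use strict positivity at $\de M$, and part (ii) shows that some such hypothesis has to be added. Condition \eqref{strict} does hold in the application to geodesic rays given there.

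We give two applications to big classes. The first was proved in \cite{CM} for classes which are also nef.

\begin{corollary}\label{geo}
Let $X$ be a compact K\"ahler manifold without boundary, and let $\theta+\ddbar\psi_0$ and $\theta+\ddbar\psi_1$ be K\"ahler currents with analytic singularities along $Z$, with $\psi_0-\psi_1$ bounded. Then the weak geodesic joining them lies in $C^{1,1}_{\rm loc}((X\setminus Z)\times\Sigma)$, where $\Sigma=\{1\le|\tau|\le e\}$.
\end{corollary}

\begin{theorem}\label{env}
Let $\de M=\emptyset$, assume \eqref{psi}, and let $h\in C^{1,1}(M)$. Then
$$P_\theta(h)=\sup\{v\in{\rm PSH}(M,\theta)\ |\ v\le h\}$$
lies in $C^{1,1}_{\rm loc}(M\setminus E)$. In particular, if $M$ is K\"ahler and $[\theta]$ is a big class, then $P_\theta(h)$ is locally $C^{1,1}$ away from the non-K\"ahler locus.
\end{theorem}

This was known for big line bundles \cite{Be2} and, with smooth $h$, for nef and big classes \cite{CTW}. For general big classes Di Nezza-Trapani \cite{DT} proved that the Laplacian is locally bounded.

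The main step is a local boundary estimate which is sublinear in the supremum of the Hessian (Proposition \ref{bdry}). We follow Krylov's scheme of a weakly interior estimate followed by a one-sided third order estimate, as developed in \cite{ITW,DS}. The shape of the barrier and of the vector field in Lemma \ref{key} also comes from these works. What is new is that the barrier involves the ratio of the solution to a defining function, which takes the place of pseudoconvexity, and that the argument localizes with polynomial control of the constants.

To avoid nefness we add to $\theta$ a non-closed form supported near $E$. Guyett-McGowan \cite{GM} recently proved smoothness for nondegenerate equations in big classes by a different approximation.

\section{Proof of Theorem \ref{main}}\label{sec2}

Subtracting constants, we may assume that $\psi\le\vp_0\le0$. Fix a smooth convex function $\Theta$ on $\mathbb R$ which is $0$ for $t\le-1$ and $t$ for $t\ge1$. Fix also a smooth $\chi\ge0$ which is $1$ for $t\le1$ and $0$ for $t\ge2$. For $j\ge2$ and a large constant $C_2$ put
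\begin{equation}\label{approx}
\begin{gathered}
\vp_j=(1-\tfrac1j)\vp_0+\tfrac1j\psi,\qquad \uu_j=\Theta(\vp_j+j)-j,\\
\theta_j=\theta+C_2\chi(\psi+j)\omega .
\end{gathered}
\end{equation}
Then $\uu_j$ and $\theta_j$ are smooth on all of $M$, and $\psi\le\vp_j\le\uu_j\le0$. Choose smooth $f_j>0$, with $f_j^{1/n}$ bounded in $C^2$, such that
$$\tfrac{\delta}{4j}\le f_j^{1/n}-(1-\tfrac1j)f^{1/n}\le\tfrac{3\delta}{4j}.$$

We claim that $\theta_j+\ddbar\uu_j>0$ and $(\theta_j+\ddbar\uu_j)^n\ge f_j\omega^n$. Where $\vp_j+j\ge1$ we have $\uu_j=\vp_j$, and the claim follows from the concavity of $\det^{1/n}$. Elsewhere $\chi(\psi+j)=1$, and since $0\le\Theta'\le1$ we get $\theta_j+\ddbar\uu_j\ge(C_2-|\theta|)\omega$. This proves the claim for $C_2$ large. It also shows that $\theta_j,\uu_j$ satisfy \eqref{strict} uniformly in $j$.

By \cite[Theorem 1.1]{GL}, on a compact Hermitian manifold with boundary and for any smooth reference form, a smooth subsolution of an equation with smooth positive right hand side gives a smooth solution above it with the same boundary values. So there are $u_j\in C^\infty(M)$ with
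\begin{equation}\label{uj}
\begin{gathered}
(\theta_j+\ddbar u_j)^n=f_j\omega^n,\qquad\theta_j+\ddbar u_j>0,\\
u_j\ge\uu_j,\qquad u_j|_{\de M}=\uu_j .
\end{gathered}
\end{equation}

\begin{theorem}\label{ap}
There are $B,C$ independent of $j$ such that $u_j\le C$ and
$$|\nabla u_j|+|\nabla^2u_j|\le Ce^{-B\psi}\qquad\text{on }M\setminus E.$$
\end{theorem}

Let us first deduce Theorem \ref{main}. A subsequence of $u_j$ converges in $C^1_{\rm loc}(M\setminus E)$ to a function $\vp$ with the same bounds. On a compact subset of $M\setminus E$ we have $\theta_j=\theta$ for $j$ large, and $\uu_j\to\vp_0$. Hence $\vp$ solves \eqref{DP}, by the continuity of the products $(\ddbar\,\cdot)^k$ under uniform convergence of psh functions \cite{BT}. Being bounded above, $\vp$ extends across the closed pluripolar set $E$ as a $\theta$-psh function.

Suppose now that $f=0$, and let $v$ be a competitor for the envelope. The function $(1-\frac1j)v+\frac1j\psi-u_j$ tends to $-\infty$ at $E$ and has nonpositive upper limits at $\de M$. At an interior maximum we would have $\theta_j+\ddbar u_j\ge\frac\delta j\omega$, contradicting $f_j^{1/n}\le\frac{3\delta}{4j}$. So this function is nonpositive, and $v\le\vp$ on $M\setminus E$. As $\vp$ is itself a competitor, Theorem \ref{main} follows.

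\medskip

The proof of Theorem \ref{ap} requires some local preliminaries. For a parameter $\La\ge2$, we write $\La^*$ for a power $\La^N$ whose exponent depends only on $n$ and may change from line to line, and $\La^{-*}$ for its reciprocal. In holomorphic coordinates we identify $\xi\in\mathbb C^n$ with a real tangent vector, so that $\xi u=2\Re(\xi^ku_k)$. We write $D$ for Euclidean derivatives.

Consider a solution of
\begin{equation}\label{loc}
\ti g_{i\ov j}:=g_{i\ov j}+u_{i\ov j}>0,\qquad\det\ti g=f,\qquad \|g\|_{C^2},\ \|f^{1/n}\|_{C^2}\le\La,
\end{equation}
where $g$ is a Hermitian matrix, not necessarily positive. For a $(1,0)$ form $\ell$, set
$$L=\ti g^{i\ov j}\de_i\de_{\ov j},\qquad \T=\sum_i\ti g^{i\ov i},\qquad\|\ell\|^2=\ti g^{i\ov j}\ell_i\ov{\ell_j}.$$
We have $\T\ge nf^{-1/n}\ge1/\La$. If $\T\le1/\eta$, then every eigenvalue of $\ti g^{-1}$ is at least $\eta^{n-1}\La^{-n}$. Therefore
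\begin{equation}\label{one}
1\le\eta\T+\La^n\eta^{1-n}\frac{\|\ell\|^2}{|\ell|^2}\qquad\text{for all }\eta>0,\ \ell\neq0.
\end{equation}

Define the quadratic form
$$\Phi(\xi)=D^2u(\xi,\xi)+(\xi u)^2,$$
and let $\de_\xi\Phi$ be the $(1,0)$ form with components $\de\Phi/\de\xi^i$. We will differentiate the equation along holomorphic vector fields, as in \cite{DS,GMYZ}.

\begin{lemma}\label{var}
Let $X$ be a holomorphic vector field near $p$, and write $\xi=X(p)$ and $P^k_i=\de_iX^k(p)$. Then at $p$,
\begin{equation}\label{first}
L(Xu)=\xi\log f+2\Re P^k_k-\ti g^{i\ov j}\,\xi g_{i\ov j}-2\Re\big(\ti g^{i\ov j}P^k_ig_{k\ov j}\big).
\end{equation}
If $|\xi|,|P|\le\La$, then
\begin{equation}\label{second}
|L(Xu)|\le\La^*\T,\qquad L\big(D^2u(X,X)\big)\ge-\La^*\T .
\end{equation}
If also $|Du(p)|\le\La$, then
\begin{equation}\label{LPhi}
L(\Phi(X))\ge\tfrac14\|\de_\xi\Phi\|^2-\La^*\T .
\end{equation}
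\end{lemma}

\begin{proof}
Since $X$ is holomorphic, $L$ of a function of $(z,X(z))$ at $p$ depends only on $\xi$ and $P$. So we may assume that $X$ is affine. Let $F_t(z)=z+tX(z)$ and
$$\ti g_t=F_t^*\ti g=F_t^*g+\big((u\circ F_t)_{i\ov j}\big).$$
By the arithmetic-geometric means inequality, at $p$ we have
$$\mathrm{tr}_{\ti g}\ti g_t\ge nf(p)^{-1/n}\,|\det(I+tP)|^{2/n}f^{1/n}(p+t\xi),$$
with equality at $t=0$. So at $t=0$ the first derivatives of the two sides agree, and the second derivatives satisfy the same inequality. The first two derivatives of $u\circ F_t$ are $Xu$ and $D^2u(X,X)$. Using $nf^{-1/n}\le\T$, we obtain \eqref{first} and \eqref{second}.

Finally, $L((Xu)^2)=2\|\de(Xu)\|^2+2(Xu)L(Xu)$ and $\de(Xu)=\frac12\de_\xi\Phi+O(\La^*)$. This gives \eqref{LPhi}.
\end{proof}

The next result is proved in Section \ref{sec3}.

\begin{proposition}\label{bdry}
There is $\alpha=\alpha(n)>0$ with the following property. Let $d$ be a smooth function on $\{|z|\le1/\La\}$ with $d(0)=0$, $|Dd(0)|\ge1/\La$ and $\|d\|_{C^4}\le\La$. Let $w$ be a smooth solution of \eqref{loc} on $U=\{|z|\le1/\La,\ d\ge0\}$. Assume that $g(0)\ge\La^{-1}I$ on $\ker\de d(0)$, and that for some $K\ge1$,
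$$w\ge0,\qquad w|_{\{d=0\}}=0,\qquad|Dw|\le\La,\qquad|D^2w|\le K .$$
Then $|D^2w(0)|\le\La^*K^{1-\alpha}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ap}]
We drop the index $j$ from $u_j$ and $\uu_j$, and compute in a fixed finite atlas. The constants $c,C$ are independent of $j$ and of the large parameter $A$ below. Since $\mathrm{tr}_\omega\ddbar u\ge-C$ and $u\le0$ on $\de M$, we have $u\le C$.

Fix $\sigma>0$ with $\sigma|\theta|\le\delta/2$, and put $\ti u=u-(1+\sigma)\psi$. From $u\ge\psi$, $\theta_j\ge\theta$ and \eqref{psi} we get
\begin{equation}\label{tiu}
\sigma|\psi|\le\ti u\le C|\psi|,\qquad L\ti u\le n-c\T .
\end{equation}

Given $p\notin E$, let $\La=C_1e^{-B_1\psi(p)}$, where $B_1,C_1$ are large and independent of $j$ and $p$. \emph{We allow $C_1$, but not $B_1$, to depend on $A$.} The function $e^{B\psi}$ is Lipschitz by \eqref{psi}, so we may assume that $|\psi-\psi(p)|\le1$ on the ball of radius $1/\La$ about $p$. We may also assume that on this ball $\La$ bounds $1+\ti u$, the $C^4$ norms of $\psi$ and $\uu$, and the $C^2$ norm of $\theta_j$. Note that $|\theta_j|\le C$.

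\smallskip
\emph{The gradient estimate.} This is a variant of the arguments of \cite{Bl,PS}. Let $\Psi(t)=At+\log(1+t)$. The quantity $e^{-\Psi(\ti u)}|\nabla u|$ tends to $0$ at $E$, because $u$ is smooth on $M$. Let $p\notin E$ be a maximum point and let $\lambda=|\nabla u(p)|$. It is enough to show that $\lambda\le\La^*$. Indeed, by \eqref{tiu} the maximum is then uniformly bounded once $A\sigma/B_1$ is large.

Suppose that $p\in\de M$. Near $p$, the function $w=u-\uu$ satisfies $0\le w\le\La^*$ and $\Delta w\ge-\La^*$, and it vanishes on $\de M$. Comparing it with $\La^*(|z-p|^2+d-Nd^2)$, where $d$ is the distance to $\de M$ and $N$ is a large uniform constant, we get $\lambda\le\La^*$.

Suppose that $p$ is interior. Take an $\omega$-unit vector $\xi$ with $\xi u=\lambda$, and extend it with constant coefficients. Let $X=(1-m)\xi$, where $m$ is the affine holomorphic function with
$$m(p)=0,\qquad\de m=2\,\de\log\big(e^{\Psi(\ti u)}|\xi|_\omega\big)(p).$$
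Then $e^{\Psi(\ti u)}|X|_\omega$ has a critical point at $p$, and $\log|1-m|$ is pluriharmonic. Since $Xu/(e^{\Psi(\ti u)}|X|_\omega)$ has a local maximum at $p$, \eqref{tiu} gives
$$L(Xu)\le\lambda\big((A+1)n-(cA-C)\T-\La^{-2}\|\de\ti u\|^2\big).$$
On the other hand, $P^k_i=-\xi^km_i$ with $\de m=2\Psi'\de\ti u+O(1)$. So \eqref{first} gives
$$L(Xu)\ge-\La^*\T-\La\lambda-\La\|\de\ti u\|^2 .$$
Take $A$ large. If $\lambda$ exceeds a suitable $\La^*$, we deduce that
$$\T+\tfrac12\La^{-2}\|\de\ti u\|^2\le2\La,\qquad|\de\ti u|\ge\lambda/C.$$
By \eqref{one} we have $2\La\le\frac12\T+\La^*\lambda^{-2}\|\de\ti u\|^2$. Hence $\lambda\le\La^*$, as desired.

\smallskip
\emph{The Hessian estimate.} Increasing $B_1$ and $C_1$, we may now assume that $|Du|$ and $|D\ti u|$ are at most $\La$ on the ball about $p$. Let $\nabla$ be the Chern connection of $\omega$ and put
$$\hat\Phi(\xi)=\nabla du(\xi,\xi)+(\xi u)^2=\Phi(\xi)-Yu,\qquad Y^k=\Gamma^k_{il}\xi^i\xi^l.$$
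With a new constant $A$, maximize $e^{-A\ti u}\hat\Phi(\xi)$ over $\omega$-unit vectors. We may assume that the maximum is positive. It is then attained at some $(p,\xi)$ with $p\notin E$, and we put $\lambda=\hat\Phi(\xi)$.

Since $\Delta u\ge-C$, an upper bound for $D^2u$ controls $|D^2u|$. So, as before, it is enough to show that $\lambda\le\La^*$. We may assume that $\lambda$ exceeds any given $\La^*$. Then $|D^2u(p)|\le C\lambda$, and $|D^2u|\le\La^*\lambda$ on the ball about $p$.

If $p\in\de M$, we apply Proposition \ref{bdry} to $w=u-\uu$, with $g$ the matrix of $\theta_j+\ddbar\uu$. Its hypotheses hold by \eqref{strict} and \eqref{uj}. We get $\lambda\le\La^*\lambda^{1-\alpha}$, and hence $\lambda\le\La^*$.

If $p$ is interior, let $X=(1-m)\xi$, where now $\de m=\de\log(e^{A\ti u}|\xi|^2_\omega)(p)$. The maximum principle gives
$$L(\hat\Phi(X))\le\lambda\big(An-(cA-C)\T\big).$$
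For $Y^k=\Gamma^k_{il}X^iX^l$ we have
$$L(Y^ku_k)=Y^kLu_k+\ti g^{i\ov l}\big(Y^k_i\,u_{k\ov l}+Y^k_{\ov l}\,u_{ki}+Y^k_{i\ov l}\,u_k\big).$$
Here $|Y^k_{\ov l}|\le C$, because $X$ is holomorphic. Writing $u_{k\ov l}=\ti g_{k\ov l}-(\theta_j)_{k\ov l}$ and using \eqref{second}, we get $|L(Yu)|\le(C\lambda+\La^*)\T$.

Put $\ell=\de_\xi\Phi$. Then $|\ell|\ge\lambda/C$, since $\Re\ell(\xi)=\Phi(\xi)\ge\lambda/2$. For $A$ large, \eqref{LPhi} and \eqref{one} now give
$$\tfrac14\|\ell\|^2+(\lambda-\La^*)\T\le An\lambda\le\tfrac12\lambda\T+\La^*\lambda^{-1}\|\ell\|^2 .$$
Thus $\lambda\le\La^*$, which finishes the proof.
\end{proof}

\section{The boundary estimate}\label{sec3}

This section contains the proof of Proposition \ref{bdry}. Write
$$U_r=U\cap\{|z|\le r\},\qquad S_r=U_r\cap\{d=0\}.$$
The radius $r$ is always of the form $\La^{-*}$, and we will shrink it finitely many times without comment. Here $C$ denotes constants depending only on $n$. We may assume that $K$ exceeds any given $\La^*$, since otherwise there is nothing to prove.

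We may make holomorphic changes of coordinates with bounds $\La^*$. We may also add to $w$ a function of $C^4$ norm at most $\La^*$ which vanishes on $\{d=0\}$, subtracting its complex Hessian from $g$. These operations do not affect the conclusion.

\subsection*{A barrier and first derivatives}
Following \cite{Gu}, let $v=w+td-Nd^2$. Take first $N=\La^*$ large and then $t=\La^{-*}$ small. On $U_r$ we then have
$$\ti g_{i\ov j}-v_{i\ov j}=g_{i\ov j}-(t-2Nd)d_{i\ov j}+2Nd_id_{\ov j}\ge\tfrac1{4\La}\delta_{ij}+Nd_id_{\ov j},$$
and, by \eqref{one}, $n\le\frac1{8\La}\T+N\|\de d\|^2$. Hence
\begin{equation}\label{v}
Lv\le-\La^{-*}\T,\qquad\La^{-*}d\le v\le\La^*d\qquad\text{on }U_r.
\end{equation}
Replacing $w$ by $v$, we may assume that $g\ge\La^{-*}I$ and $w\ge\La^{-*}d$. We keep $v$ fixed from now on.

Let $V$ be the intersection of $U_r$ with a ball, and let $s\ge0$. By \eqref{v} and the maximum principle,
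\begin{equation}\label{comp}
F\le b\ \text{ on }\de V,\quad L(F-b)\ge-s\T\quad\Longrightarrow\quad F\le b+\La^*s\,d\ \text{ on }V.
\end{equation}

Let $\tau$ be a unit vector tangent to $\{d=0\}$ at $x\in S_{r/2}$. There is an affine holomorphic vector field $X$ with
\begin{equation}\label{X}
X(x)=\tau,\qquad|DX|\le\La^*,\qquad|Xd|\le\La^*|z-x|^2 .
\end{equation}
Indeed, take $X=\tau+m\,e$, where $e$ is a constant vector with $\de d(e)=1$ at $x$, and $m$ is the affine holomorphic function vanishing at $x$ such that $-2\Re m$ is the linear part of $\tau d$ at $x$.

Put $\mu=w/d$, a smooth function with $Dw=\mu Dd$ on $S_r$. By \eqref{X} we have $|Xw|\le\La^*|z-x|^2$ on $\de U_r$. So \eqref{second} and \eqref{comp} give $|Xw|\le\La^*(|z-x|^2+d)$. Differentiating at $x$, we find $|D^2w(\tau,\cdot)|\le\La^*$. Therefore $Dw$ and $\mu$ are $\La^*$-Lipschitz on $S_r$, and
\begin{equation}\label{mixed}
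|D^2w(\xi,\xi)|\le\La^*\big(|\xi|^2+K|\de d(\xi)|^2\big)\qquad\text{on }S_r .
\end{equation}

For a constant unit vector $\xi$ and $0<\eta\le1$, we now have $\xi w-\xi w(0)\le\eta+\La^*|z|^2/\eta$ on $\de U_r$. Apply \eqref{comp} and, at a given point $z$, take $\eta=|z|^{1/2}$. This gives $|Dw(z)-Dw(0)|\le\La^*|z|^{1/2}$, and hence
\begin{equation}\label{holder}
|\mu-\mu(0)|\le\La^*|z|^{1/2}\qquad\text{on }U_r .
\end{equation}

\subsection*{A normalization}
We claim that we can arrange that on $U_r$,
\begin{equation}\label{norm}
\tfrac12d\le w\le2d,\qquad g\ge\tfrac12I,\qquad|D^2d|\le C .
\end{equation}
The point is that these constants do not involve $\La$.

Since $\mu(0)\ge\La^{-*}$, we may multiply $d$ by $\mu(0)$, so that $Dw(0)=Dd(0)$. Let $H=(d_{i\ov j})$. At $0$, the complex Hessian of $w-d$ vanishes on $\ker\de d$. So on this subspace $g+H>0$, and hence $g+\frac34H\ge\frac14g$. Replacing $d$ by $d+\La^*d^2$, we obtain $g+\frac34H\ge0$ on all of $\mathbb C^n$ at $0$.

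Now replace $(w,d,g)$ by $(w-\frac12d,\ \frac12d,\ g')$, where $g'=g+\frac12H$. We still have $Dw(0)=Dd(0)$. At $0$ we have $g'\ge\frac13g$, so the complex Hessian $g'-g$ of the new $d$ lies between $-2g'$ and $g'$. A linear change of coordinates makes $g'(0)=I$, and a quadratic one makes $d_{ij}(0)=0$. The estimates \eqref{v}--\eqref{holder} persist, and shrinking $r$ gives \eqref{norm}.

\subsection*{A weakly interior estimate}
For $0<\ve\le r$ put $d_\ve=d+\ve$ and $w_\ve=w+\ve$. We may assume that both are at most $1$. For small constants $a$ and $\gamma$, depending only on $n$, define the Hermitian form
$$G(\xi)=\kappa_1|\xi|^2+\kappa_2|\de d(\xi)|^2,\qquad\kappa_1=w_\ve^{1-\gamma},\qquad\kappa_2=a\,w_\ve^{\gamma}d_\ve^{-2\gamma}.$$
By \eqref{norm},
\begin{equation}\label{ratio}
\frac a2\le\frac{\kappa_2d_\ve}{\kappa_1}\le2a,\qquad\frac{Lw}{w_\ve}\le\frac{2n-\T/4}{d_\ve}.
\end{equation}

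\begin{lemma}\label{key}
We can choose $a,\gamma$ and $r$ so that the following holds. For $p\in U_r$ and $|\xi|=1$, let
$$X=\xi+c\,(z-p),\qquad c=\gamma\,\frac{\de d(\xi)}{d_\ve}(p).$$
Then at $p$,
$$L(G(X))\le-\frac\gamma{32}\T+\La^*\ve^{-2}\|\de_\xi G\|^2 .$$
\end{lemma}

\begin{proof}
Let $\zeta=d_kX^k$, and at $p$ put
$$x=\frac{\|\de d\|}{d_\ve},\qquad y=\frac{\|\de w\|}{w_\ve},\qquad\mathcal A=\frac{\kappa_1\T}{d_\ve},\qquad\mathcal B=\frac{\kappa_2|\zeta|^2\T}{d_\ve}.$$
Since $\kappa_1$ is a concave function of $w$, we obtain from \eqref{ratio} and Young's inequality that
\begin{equation}\label{part1}
\begin{split}
L(\kappa_1|X|^2)&\le(1-\gamma)\kappa_1\frac{Lw}{w_\ve}+2\kappa_1y|c|\sqrt\T+\kappa_1|c|^2\T\\
&\le\frac{2n\kappa_1}{d_\ve}-\Big(\frac18-\frac{4\gamma}a\Big)\mathcal A+\frac\gamma2\kappa_2|\zeta|^2y^2+\frac{2\gamma^2}a\mathcal B .
\end{split}
\end{equation}

For the other term of $G$, we have $\|\de\log\kappa_2\|\le\gamma(y+2x)$ and
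\begin{equation}\label{k2}
\frac{L\kappa_2}{\kappa_2}=\gamma\frac{Lw}{w_\ve}-2\gamma\frac{Ld}{d_\ve}-\gamma y^2+2\gamma x^2+\|\de\log\kappa_2\|^2 .
\end{equation}
Moreover $\zeta_i=d_{ik}\xi^k+cd_i$, $\zeta_{\ov j}=d_{k\ov j}\xi^k$ and $L\zeta=\xi^kLd_k+cLd$. By \eqref{norm} and the choice of $c$,
\begin{equation}\label{zeta}
\begin{split}
\big\|\de|\zeta|^2\big\|&\le|\zeta|\big(C\sqrt\T+\gamma|\zeta|x\big),\\
L|\zeta|^2&\le2\gamma|\zeta|^2\frac{Ld}{d_\ve}+2\gamma^2|\zeta|^2x^2+C\T+\La^*|\zeta|^2\T .
\end{split}
\end{equation}
In $L(\kappa_2|\zeta|^2)$, the terms involving $Ld$ from \eqref{k2} and \eqref{zeta} cancel. This is why the sign of the Levi form plays no role. The cross term is at most $C\gamma^2\kappa_2|\zeta|^2(x^2+y^2)+C\kappa_2\T$, and $\kappa_2\T\le2a\mathcal A$. So for $\gamma$ small,
\begin{equation}\label{part2}
\begin{split}
L(\kappa_2|\zeta|^2)\le{}&\frac{2n\kappa_2|\zeta|^2}{d_\ve}-\Big(\frac\gamma4-\La^*d_\ve\Big)\mathcal B+Ca\mathcal A\\
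&-\frac\gamma2\kappa_2|\zeta|^2y^2+C\gamma\kappa_2|\zeta|^2x^2 .
\end{split}
\end{equation}

To control the last term, let $\ell=\de_\xi G$, so that $\ell_i=\kappa_1\ov{\xi^i}+\kappa_2\ov\zeta d_i$. Then $\kappa_2|\zeta|d_\ve x\le\|\ell\|+\kappa_1\sqrt\T$, which gives
$$\kappa_2|\zeta|^2x^2\le\frac{2\|\ell\|^2}{\kappa_2d_\ve^2}+\frac4a\mathcal A .$$
Adding \eqref{part1} and \eqref{part2}, and writing $G$ for $G(\xi)$, we get
\begin{align*}
L(G(X))\le{}&\frac{2nG}{d_\ve}-\Big(\frac18-Ca-\frac{C\gamma}a\Big)\mathcal A\\
&-\Big(\frac\gamma4-\frac{2\gamma^2}a-\La^*d_\ve\Big)\mathcal B+\frac{C\|\ell\|^2}{\kappa_2d_\ve^2}.
\end{align*}
Choose $a$, then $\gamma$, then $r$ so small that both brackets are at least $\gamma/8$. We have $\mathcal A+\mathcal B=G\T/d_\ve$. Also $|\ell|\ge\ell(\xi)=G$, so \eqref{one} gives $2n\le\frac\gamma{16}\T+\La^*\|\ell\|^2/G^2$. The lemma now follows from \eqref{ratio} and $G\ge\kappa_1\ge d_\ve/2\ge\ve/2$.
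\end{proof}

\begin{lemma}\label{weak}
There is $\alpha=\alpha(n)\in(0,\frac14)$ such that, after shrinking $r$,
$$D^2w(\xi,\xi)\le\La^*K^{1-4\alpha}\,\frac{|\xi|^2}d\qquad\text{on }U_r.$$
\end{lemma}

\begin{proof}
By \eqref{v}, the function $b=r^{-2}(|z|^2+\La^*v)\ge0$ satisfies $Lb\le0$. We have $b\ge1$ on $\{|z|=r\}$, and $b\le\gamma/4$ on $U_{r'}$ for some $r'=\La^{-*}$. Put $\phi=2b\log(1/\ve)$. With $\Phi$ formed from $w$, let
$$Q=\max\Big\{\frac{\Phi(\xi)}{e^\phi G(\xi)}\ \Big|\ z\in U_r,\ |\xi|=1\Big\},$$
attained at $(p,\xi)$. We may assume that $Q>0$.

If $p\in S_r$, then $G=\ve^{1-\gamma}|\xi|^2+a\ve^{-\gamma}|\de d(\xi)|^2$ at $p$. So \eqref{mixed} gives $Q\le\La^*(\ve^{-1}+K\ve^\gamma)$. If $|p|=r$, then $e^\phi G\ge\ve^{-1}$, and so $Q\le\La^*K\ve$.

Suppose that $p$ is interior. Take $X$ as in Lemma \ref{key}, and let $X'=(1-m)X$, where $m$ is affine holomorphic with $m(p)=0$ and $\de m=\de\phi(p)$. Then $|DX'(p)|\le\La^*/\ve$. Since $G$ is Hermitian, $e^\phi G(X')=e^\phi|1-m|^2G(X)$. The factor $e^\phi|1-m|^2$ has a critical point at $p$, so at $p$,
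$$L(e^\phi G(X'))=e^\phi\big(L(G(X))+G\,L\phi\big)\le e^\phi L(G(X)).$$

Let $Q'=Qe^{\phi(p)}\ge Q$ and $\ell=\de_\xi G$. Maximality in $\xi$ gives $\de_\xi\Phi=Q'\ell$. The function $\Phi(X')-Qe^\phi G(X')$ has a local maximum at $p$. Using Lemma \ref{key}, and \eqref{LPhi} with $\La^*/\ve$ in place of $\La$, we obtain
$$\tfrac14Q'^2\|\ell\|^2-(\La/\ve)^*\T\le Q'\Big(-\frac\gamma{32}\T+\La^*\ve^{-2}\|\ell\|^2\Big).$$
Hence $Q\le(\La/\ve)^{N_1}$ for some $N_1=N_1(n)\ge1$.

Now choose $\ve=K^{-1/(N_1+1)}$, which we may assume is at most $r$. Then $\ve^{-N_1}=K\ve$, so in all cases $Q\le\La^*K\ve^\gamma$. On $U_{r'}$ we have $e^\phi\le\ve^{-\gamma/2}$ and $G(\xi)\le\La^*|\xi|^2/d$. This proves the lemma with $4\alpha=\gamma/(2N_1+2)$.
\end{proof}

\subsection*{The double normal derivative}
We first show that $\mu$ is semiconcave along the boundary, with constant $\La^*K^{1-\alpha}$. Take $x,\tau,X$ as in \eqref{X}, use coordinates centered at $x$, and set
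$$F=XX\big(w-\mu(x)d\big)=d\,XX\mu+2(X\mu)(Xd)+(\mu-\mu(x))\,XXd .$$
We have $XXw=D^2w(X,X)+Yw$, where $Y=DX\cdot X$ is again affine holomorphic. So $LF\ge-\La^*\T$ by \eqref{second}.

On $\{d=0\}$ the normal component of $X$ is at most $\La^*|z|^2$. There $|D\mu|\le\La^*K$, while the tangential derivatives of $\mu$ are at most $\La^*$. Thus $|X\mu|\le\La^*(1+K|z|^2)$. Since also $|XXd|\le\La^*|z|$, we get
\begin{equation}\label{Fb}
F\le\La^*(|z|^2+K|z|^4)\qquad\text{on }\{d=0\}.
\end{equation}
The same bound is trivially true on $\{|z|=r/2\}$. By \eqref{comp} and by Lemma \ref{weak}, respectively, on $U_{r/2}$ we have
$$F\le\La^*(|z|^2+K|z|^4+Kd)\qquad\text{and}\qquad F\le\La^*K^{1-4\alpha}/d .$$
Using the first bound where $d\le K^{-2\alpha}$ and the second elsewhere, we find
$$F\le\La^*(K^{1-2\alpha}+K|z|^4).$$

Let $\rho=K^{-\alpha/2}$, which we may assume is at most $r/2$. The last inequality and \eqref{Fb} give $F\le\La^*K^{1-\alpha}|z|^2$ on $\de U_\rho$. So by \eqref{comp},
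$$F\le\La^*K^{1-\alpha}(|z|^2+d)\qquad\text{on }U_\rho .$$
At $x$ we have $F=0$ and $DF=(XX\mu)Dd$. Hence $XX\mu(x)\le\La^*K^{1-\alpha}$.

Let $\Gamma$ be a curve in $\{d=0\}$ with $\Gamma(0)=x$, $\Gamma'(0)=\tau$ and $|\Gamma''(0)|\le\La^*$. Since $XXd(x)=0$, the vector $\Gamma''(0)-Y(x)$ is tangent to $\{d=0\}$. Therefore
\begin{equation}\label{semi}
(\mu\circ\Gamma)''(0)=XX\mu(x)+D\mu\big(\Gamma''(0)-Y(x)\big)\le\La^*K^{1-\alpha}.
\end{equation}

We now return to the original origin, and let $\nu$ be the inner unit normal there, regarded as a constant vector. On $S_r$ we have $\nu w=\mu\,\nu d$ and $\nu d>0$. Apply \eqref{semi} along the curves in $S_r$ lying over the rays of the tangent hyperplane at $0$. We obtain a real affine function $l$, with $l(0)=\nu w(0)$ and $|Dl|\le\La^*$, such that
$$\nu w-l\le\La^*K^{1-\alpha}|z|^2\qquad\text{on }S_r.$$
This is also trivially true on $\{|z|=r\}$. By \eqref{second} and \eqref{comp}, it follows that $\nu w-l\le\La^*K^{1-\alpha}(|z|^2+d)$ on $U_r$. Differentiating at $0$ gives
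$$D^2w(\nu,\nu)(0)\le\La^*K^{1-\alpha}.$$
We already know that $|D^2w(\tau,\cdot)|\le\La^*$ for unit tangent vectors $\tau$, and that $\Delta w\ge-\La^*$. This completes the proof of Proposition \ref{bdry}.\qed

\section{Degenerate boundary data}

Here we prove Theorem \ref{sharp}. Let $\eta\ge0$ be smooth and supported in $[-1,1]$, with $\eta(0)=1$. Let $\rho$ be the smooth convex function on $\mathbb R$ which vanishes for $t\le0$ and satisfies
$$\rho''(t)=e^{-1/t}\Big(1+\sum_{j\ge2}j^3\eta\big(j^5(t-1/j)\big)\Big)\qquad\text{for }t>0.$$
The $j$-th term of the sum contributes $O(j^{-2}e^{-j})$ to $\int\rho''$. So at $t=1/j$ we have
$$\rho\ge cj^{-4}e^{-j},\qquad\rho'\le Cj^{-2}e^{-j},\qquad\rho''\ge j^3e^{-j},$$
and therefore
\begin{equation}\label{blow}
\frac{\rho^2\rho''}{(\rho')^3}(1/j)\ge cj .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let
\begin{gather*}
M=\{\rho(|z_1|^2-1)-\rho(1-|z_1|^2)+|z_2|^2\le1\}\subset\mathbb C^2,\\
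\vp_0=\rho(|z_1|^2-1)+|z_2|^2 .
\end{gather*}
Then $M$ is compact with smooth boundary, and $\vp_0$ is smooth and psh. Considering separately $|z_1|\ge1$ and $|z_1|<1$, we see that $\vp_0=\max(1,|z_2|^2)$ on $\de M$. This last function is psh and independent of $z_1$, so it is the solution, by the maximum principle on the slices $\{z_2={\rm const}\}$. It is not differentiable at the interior points with $|z_1|<1$ and $|z_2|=1$.

(ii) The domain $\Omega=\{\rho(|z_1|^2-1)+|z_2|^2<1\}\subset\mathbb C^2$ is bounded, smooth and convex. So $M=(\mathbb P^1\times\mathbb P^1)\setminus\Omega$ has weakly pseudoconcave boundary.

Let $\theta=\theta_1(z_1)+\theta_2(z_2)$, where $\theta_2$ is the Fubini-Study form and $\theta_1\ge0$ is positive on $\{|z_1|\le\frac12\}$ and zero on $\{|z_1|\ge1\}$. This form differs from a K\"ahler form by $\ddbar$ of a smooth function, so it suffices to work with it. Choose smooth functions $k$ and $\chi\ge0$ on $\mathbb P^1$, with $k=|z_1|^{-2}$ for $|z_1|\ge\frac12$ and $\chi=(1-|z_2|^2)^2$ for $|z_2|\le1$. Set
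$$\vp_0=\ve\,k(z_1)\chi(z_2).$$

For $\ve$ small we have $\theta+\ddbar\vp_0\ge0$. This is clear where $|z_1|\le\frac12$. Elsewhere use the coordinate $1/z_1$ and a $\theta_2$-unit frame in the second factor. The diagonal entries are then at least $\ve\chi$ and $\frac12$, and the off-diagonal entry has modulus at most $2\ve|\de\chi|$. This suffices, because $|\de\chi|^2\le C\chi$ for a smooth nonnegative function on $\mathbb P^1$.

Let $t(s)$, for $0<s\le1$, be the inverse function of $\rho$. Put $V(s)=s^2/(1+t(s))$, and define
$$v=\ve V(1-|z_2|^2)\ \text{ for }|z_2|<1,\qquad v=0\ \text{ for }|z_2|\ge1.$$
Then $v=\vp_0$ on $\de M$. Since $t$ is concave we have $0\le st'\le t$. Hence $|V'|\le Cs$ and
$$V''=\frac{s^2|t''|}{(1+t)^2}+O(1),\qquad s^2|t''|=\frac{\rho^2\rho''}{(\rho')^3}(t).$$
So $v$ is $C^1$ and, for $\ve$ small, $\theta$-psh. By \eqref{blow}, its Laplacian is unbounded as $|z_2|\uparrow1$.

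It follows that the solution $\vp$ satisfies $\vp\ge v$. For $|c|<1$, the slice $M\cap\{z_2=c\}$ is a disc about $z_1=\infty$, with boundary in $\de M$, on which $\theta$ restricts to zero. The maximum principle gives $\vp\le v$ on this disc. Thus $\vp=v$ on $M\cap\{|z_2|<1\}$, and the Laplacian of $\vp$ is unbounded near the interior point $(\infty,1)$.
\end{proof}

\section{Geodesics and envelopes in big classes}

\begin{proof}[Proof of Corollary \ref{geo}]
Let $M=X\times\Sigma$, $E=Z\times\Sigma$ and $t=\log|\tau|$. By definition, the geodesic is the envelope in Theorem \ref{main} for the pullback of $\theta$, with boundary values $\psi_0$ at $t=0$ and $\psi_1$ at $t=1$. Take $C\ge1+\sup|\psi_0-\psi_1|$ and put
$$v_0=\psi_0-Ct,\qquad v_1=\psi_1-C(1-t),\qquad\vp_0=v_1+\Theta(v_0-v_1)+t(t-1),$$
with $\Theta$ as in Section \ref{sec2}. Then $\vp_0$ has the required boundary values, and $\theta+\ddbar\vp_0$ dominates a K\"ahler form on $M$. Since $\vp_0-\psi_0$ is bounded, \eqref{psi} holds with $\psi$ equal to $\vp_0$ minus a constant. So Theorem \ref{main} applies.
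\end{proof}

\begin{proof}[Proof of Theorem \ref{env}]
We combine \eqref{approx} with Berman's approximation \cite{Be}. Define $\theta_j$ and $\uu_j$ by \eqref{approx} with $\vp_0=\psi$, so that $\theta_j+\ddbar\uu_j$ is a Hermitian metric. Choose smooth $h_j\to h$ uniformly, bounded in $C^2$.

By a theorem of Cherrier \cite{Che}, for any Hermitian metric $\omega'$ on $M$, any smooth $F$ and any $\beta>0$, the equation $(\omega'+\ddbar u)^n=e^{\beta u+F}\omega'^n$ has a smooth solution with $\omega'+\ddbar u>0$. So there are smooth $u_j$ with
$$(\theta_j+\ddbar u_j)^n=e^{j(u_j-h_j)}\omega^n,\qquad\theta_j+\ddbar u_j>0 .$$
Looking at a maximum of $u_j-h_j$, we see that $j(u_j-h_j)\le C$.

Let $v\le h$ be $\theta$-psh. At a maximum of $(1-\frac1j)v+\frac1j\psi-u_j$ we have $\theta_j+\ddbar u_j\ge\frac\delta j\omega$, and so $u_j\ge h_j-\frac nj\log\frac j\delta$ there. Hence
\begin{equation}\label{low}
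u_j\ge(1-\tfrac1j)v+\tfrac1j\psi-o(1)\qquad\text{on }M.
\end{equation}
Taking $v=\psi+\min h$ gives $u_j\ge\psi-C$. After subtracting a constant from $\psi$ for the purposes of \eqref{tiu}, we may assume that $u_j\ge\psi$.

We claim that the estimates of Theorem \ref{ap} hold for $u=u_j$. Since $\det\ti g\le C$, we still have \eqref{one} and $\T\ge1/\La$. The equation entered otherwise only through Lemma \ref{var}. In its proof we now use
$$\mathrm{tr}_{\ti g}\ti g_t-n\ge\log\det\ti g_t-\log\det\ti g,$$
which is again an equality at $t=0$. We recover \eqref{first}, with $\xi\log f=j\,\xi(u-h_j)+O(|\xi|)$, and we also get
$$L\big(D^2u(X,X)\big)\ge jD^2(u-h_j)(\xi,\xi)-\La^*\T .$$

In the gradient estimate, the lower bound for $L(Xu)$ thus acquires the extra term $j\,\xi(u-h_j)\ge j(\lambda-C)$. In the Hessian estimate, the lower bound for $L(\hat\Phi(X))$ acquires the extra term
$$j\Big(\nabla d(u-h_j)(\xi,\xi)+2(\xi u)\,\xi(u-h_j)\Big)\ge j\big(\hat\Phi(\xi)-C\big)=j(\lambda-C).$$
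Both terms are nonnegative when $\lambda$ is large, and the claim follows.

A subsequence of $u_j$ therefore converges in $C^1_{\rm loc}(M\setminus E)$ to a function $u\in C^{1,1}_{\rm loc}(M\setminus E)$. It extends to a $\theta$-psh function on $M$ with $u\le h$, and by \eqref{low} it equals $P_\theta(h)$ on $M\setminus E$.

Finally, a big class on a compact K\"ahler manifold contains a K\"ahler current with analytic singularities exactly along its non-K\"ahler locus \cite[Theorem 3.17]{Bo2}. This gives the last assertion.
\end{proof}

\end{document}
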